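# Equilibrium states in Quantum Electrodynamics at every order of perturbation theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a thermal equilibrium state for quantum electrodynamics on Minkowski spacetime, at every positive temperature and to all orders of renormalized perturbation theory, with no volume cut-off and no photon mass. We start from the graphical expansion of Fredenhagen–Lindner states, in which vertices smeared in real time are joined by propagators at complex times. We separate from the photon propagator the singular part of its zero Matsubara mode and treat it as a static background. Every background yields a KMS functional with short range correlations. In the average over backgrounds, the Debye mass controls the electric lines and a Ward identity controls the magnetic ones. Every graph then converges, and only finitely many contribute at a given order in the charge. The sum is invariant and clustering, satisfies the KMS condition and the field equations, and is positive on the BRST invariant observables. Finally, we evaluate the fluctuations of the electric field, which contain a term cubic in the charge.

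## 1 Introduction

The plasma of electrons, positrons and photons is one of the oldest subjects of thermal field theory [AP60, Fr65], and its infrared problem is equally old. The zero Matsubara mode of the photon has propagator $1/(\beta\mathbf k^2)$. A line with $n$ self-energy insertions therefore produces $\int d^3\mathbf k\,\Pi(\mathbf k)^n|\mathbf k|^{-2n-2}$, which diverges unless $\Pi(0)=0$. For the electric component $\Pi(0)\neq0$, and the accepted remedy is to sum the insertions into a **Debye mass** proportional to the charge $e$. For the magnetic components no mass is generated, and gauge invariance is expected to supply the missing powers of momentum. In non-abelian theories it does not [Li80].

This picture has been organised as an effective theory of the static modes [Gi80, ApP81, BN95, An96], in which only the static propagator is resummed [AE93]. It includes an all-order argument for the vanishing of the magnetic mass [BIP95], and computations of the pressure which now reach the infrared part of order $e^6$ [GM26]. These works concern static quantities or fixed orders. They do not produce a state, namely a positive functional on the observables which satisfies the Kubo–Martin–Schwinger (KMS) condition for the real time evolution.

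On the mathematical side, Steinmann [St95] derived perturbative thermal correlation functions from the axioms and left their existence open. The Euclidean theory of a massive scalar field was treated in [KMR01]. Fredenhagen and Lindner [FL14], adapting Araki's perturbation theory [Ar73], constructed KMS states for massive scalar fields in perturbative algebraic quantum field theory (pAQFT). Extensions to a massless field and to a condensate [DHP17, BFP21] move a thermal mass into the free theory. Dirac fields in equilibrium with a classical electromagnetic field are studied in [Ga24, BM26]. When the photon is quantized, the local observables are known from the work of Dütsch and Fredenhagen [DF99], but to our knowledge no equilibrium state has been constructed. No mass can be given to the magnetic field, so the fast spatial decay used in [FL14] is not available.

We solve this problem with the expansion of Braga de Góes Vasconcellos, Drago and Pinamonti [BDP20]. There the Fredenhagen–Lindner state is a sum of graphs whose vertices are renormalized in real time and smeared with the derivative of a switching function. The lines are thermal propagators at complex times, decomposed into Matsubara modes, and the imaginary times of the vertices range independently over $[0,\beta]$. All renormalization takes place inside the vertices, so the lines can be split freely.

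We split off the singular part of the zero mode. It is constant in complex time, hence it acts as a classical background. As long as the field equation of the photon is not imposed, each background gives a KMS functional. The KMS condition therefore survives any average over backgrounds, including a resummed one. It remains to show that this average is finite, that it restores the field equations, and that it is positive.

The outcome is Theorem 3.2. The state is an asymptotic series in $e$ whose terms depend on $e$ also through the Debye mass. We do not claim that the series converges. We also keep the auxiliary functions of the construction fixed and do not discuss uniqueness.

Section 2 introduces the algebra, the time evolution and the BRST operator. Section 3 contains the graphical expansion and the proofs of the main theorems. Section 4 works out an example.

## 2 Introduction to QED in pAQFT

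We use the signature $(-,+,+,+)$ and the Feynman gauge. The fields are a Dirac field of mass $m>0$, with current $j^\mu$, and the **gauge multiplet** $\phi=(A_\mu,b,c,\bar c)$. The ghosts $c,\bar c$ are odd and have ghost numbers $1,-1$. The fields $A,b,c$ are Hermitian and $\bar c$ is anti-Hermitian. We write $|X|$ for the ghost parity, and all commutators are graded. The free equations are
$$\mathcal E\phi:=(\Box A,\;b-\partial\cdot A,\;\Box c,\;\Box\bar c)=0 .$$

Let $\mathcal F$ be the space of polynomial **microcausal functionals** which are even in the Dirac field. Their kernels are compactly supported distributions. Their wave front sets contain no point whose covectors lie all in $\overline{V^+}$ or all in $\overline{V^-}$. We impose the free Dirac equation by a quotient, but we do *not* impose $\mathcal E\phi=0$. A subset of $\mathcal F$ is **bounded** if degrees and supports are bounded and the kernels are bounded in Hörmander's seminorms for a fixed closed cone of the allowed type.

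For a scalar distribution $u$, let $\mathsf Pu$ be the two-point function whose nonzero entries, evaluated at $x-y$, are
$$\langle A_\mu A_\nu\rangle=\eta_{\mu\nu}u,\qquad \langle bA_\nu\rangle=-\langle A_\nu b\rangle=\partial_\nu u,\qquad \langle c\bar c\rangle=-\langle\bar cc\rangle=u .$$
The free equilibrium functional $\omega^\beta$ is quasifree, with periodic ghosts as in [HK80]. Its two-point function $w^\beta$ consists of the thermal Dirac two-point function at zero chemical potential and of $\mathsf P\Delta^\beta$, where
$$\Delta^\beta(t,\mathbf x)=\int\frac{d^3\mathbf k}{(2\pi)^3}\exp(i\mathbf k\cdot\mathbf x)\,\frac{\cosh\big(|\mathbf k|(\beta/2-it)\big)}{2|\mathbf k|\sinh(\beta|\mathbf k|/2)} .$$

Wick's rule with contraction $w^\beta$ defines a product $\star$ on $\mathcal F$, and in this representation $\omega^\beta(X)=X(0)$. If $w-w^\beta$ is smooth and graded symmetric, then $\exp\frac12\langle w-w^\beta,\delta^2\rangle$ is an isomorphism onto the algebra with contraction $w$. We transport all structures with these isomorphisms.

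The **free BRST operator** is the odd derivation given by $s_0A=\partial c$ and $s_0\bar c=b$, with $s_0=0$ on the other fields. Every $\mathsf Pu$ is $s_0$-invariant. Hence $s_0$ is a derivation of $\star$, and $s_0(X^*)=(-1)^{|X|}(s_0X)^*$.

We call a continuous operator on $C^\infty(\mathbb R^4)$ **tame** if its transpose preserves compactness of supports and the wave front set of its kernel contains only points $(x,k;y,-k)$.Composing $X\in\mathcal F$ with tame operators, in any of its arguments, gives an element of $\mathcal F$, because the lists of covectors do not change [Hö03, Thm. 8.2.13]. Differential operators are tame. So is the right inverse $G=\Delta_R\theta+\Delta_A(1-\theta)$ of $\Box$, where $\theta$ is a smooth step function of time.

In the representation $w^\beta$, the functionals which vanish on the solutions of $\mathcal E\phi=0$ form an $s_0$-invariant ideal $\mathcal I$. From $G$ we obtain a tame right inverse $\mathsf G$ of $\mathcal E$. For $X\in\mathcal I$ we have $X(\phi)=X(\phi)-X(\phi-\mathsf G\mathcal E\phi)$. Hence $X$ is a finite sum of terms
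$$\int dx\,\mathcal E\phi(x)\star Y(x)\tag{2.1}$$
whose kernels are microcausal in all variables jointly.

We fix **time-ordered products** $T$ of the local fields $j^\mu A_\mu$, $j^\mu$ and $A_\mu$. They satisfy causal factorisation, unitarity and the Wick expansion, and they map bounded sets of test functions to bounded subsets of $\mathcal F$ [BF00]. They can be chosen covariant under Poincaré transformations and charge conjugation, and such that the **Ward identity**
$$T\big(j^\mu(\partial_\mu\Lambda),F_1,\dots,F_n\big)=0\tag{2.2}$$
holds for all test functions $\Lambda$ and all entries $F_i$ of the above type [DF99, App. B], [Du19, Ch. 5]. Covariance under spatial inversion is obtained by averaging at each inductive step.

The Wick expansion in $A$ reduces (2.2) to its vacuum expectation values in $A$, so (2.2) does not require $\Box A=0$. We also allow $c$ as a factor in the entries. It is never contracted, since $\bar c$ does not occur. Then $T$ commutes with $s_0$, and (2.2) holds for $\Lambda=gc$ with $g$ a test function.

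### 2.1 Time translations and the BRST operator

Let $\chi(t)$ be smooth, zero for $t\le-1$ and one for $t\ge0$, and let $h\in C_0^\infty(\mathbb R^3)$. Set
$$V=e\int\chi h\,j^\mu A_\mu,\qquad S(V)=T\exp(-iV),\qquad R_V(F)=S(V)^{-1}\star T\big(\exp(-iV),F\big).$$
The **Bogoliubov map** $R_V$ depends on $V$ only in the past of $F$, so no cut-off in the future is needed. By $h\to1$ we mean that $h$ stays bounded in $C_b^\infty(\mathbb R^3)$ and equals one on balls which exhaust $\mathbb R^3$.

Let $\alpha_t$ be the free time evolution, and let $\dot V$ be $V$ with $\chi$ replaced by $\dot\chi$. By [FL14], the **interacting time evolution** is
$$\alpha_t^V=\operatorname{Ad}U(t)\circ\alpha_t,\qquad \dot U(t)=iU(t)\star\alpha_t(K),\qquad U(0)=1,\qquad K=R_V(\dot V).$$
It satisfies $\alpha^V_tR_V(F)=R_V(\alpha_tF)$ when $F$ and $\alpha_tF$ are supported at positive times.

Insert in $\dot V$ a partition of unity made of lattice translates of one test function. This gives $K=\sum_{y\in\mathbb Z^3}K_y$. Each $K_y$ is supported within a fixed distance of $(0,y)$ and depends on $h$ only there. At each order in $e$, the $K_y$ translated back to the origin form a bounded set. We call such an expression a **sum over cells**.

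Only finitely many cells fail to commute with a given $X\in\mathcal F$. Hence, order by order, $\alpha^V_t(X)$ becomes independent of $h$ as $h\to1$.

For a one-form $f$ put $N[f]=e\int f_\mu j^\mu c$. Following [Ho08, FR13], define
$$q=R_V\big(N[h\,d\chi]\big),\qquad sX=s_0X+i[q,X].$$
Since $q$ is a sum over cells, $sX$ also becomes independent of $h$. Moreover $q^*=q$, so that $s(X^*)=(-1)^{|X|}(sX)^*$.

**Proposition 2.1.** *There is a sum over cells $\Xi$, linear in $c$, independent of $\bar c$, and supported within a fixed distance of $\operatorname{supp}dh$, such that*
$$s_0K=\frac{d}{dt}\alpha_t^V(q)\Big|_{t=0}+\Xi .\tag{2.3}$$
*In the limit $h\to1$, $s^2=0$ and $s$ commutes with $\alpha^V_t$. In that limit $sR_V(O)=0$ whenever $O$ is a time-ordered product of fields $F_{\mu\nu}$ and $j^\mu$ smeared at positive times.*

*Proof.* Put $R(F';F)=R_V(T(F',F))-R_V(F')\star R_V(F)$. This vanishes unless $\operatorname{supp}F'$ meets the past of $\operatorname{supp}F$. The symmetry of $T$ gives
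$$R(F';F)-(-1)^{|F||F'|}R(F;F')=-[R_V(F'),R_V(F)] .\tag{2.4}$$
For any variation $\delta$ of the entries, including $\delta=s_0$,
$$\delta R_V(F)=-iR(\delta V;F)+R_V(\delta F).$$

Write $N=N[h\,d\chi]$ and $N'=N[\chi\,dh]$. By (2.2), inside time-ordered products we may replace $s_0V$ by $-N-N'$. Likewise we may replace $s_0\dot V$ by $-N[h\,d\dot\chi]-N[\dot\chi\,dh]$. Therefore
$$s_0K=iR(N+N';\dot V)-R_V\big(N[h\,d\dot\chi]+N[\dot\chi\,dh]\big),$$
$$\frac d{dt}\alpha_t(q)\Big|_{t=0}=iR(\dot V;N)-R_V\big(N[h\,d\dot\chi]\big).$$
Subtracting and using (2.4), we obtain (2.3) with $\Xi=iR(N';\dot V)-R_V(N[\dot\chi\,dh])$.

By (2.3), the commutator of $s$ with the generator of $\alpha^V_t$ is $i[\Xi,\cdot]$. It vanishes on any given $X$ when $h\to1$.

Since $N$ is odd, $T(N,N)=0$, and so $s_0q+iq\star q=iR(N';N)$. This functional is also supported near $\operatorname{supp}dh$. As $s^2=i[s_0q+iq\star q,\cdot]$, nilpotency follows.

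Finally, $s_0O=0$ and $R(O;N)=0$, while $R(N';O)=0$ as $h\to1$. Thus $s_0R_V(O)=iR(N;O)=-i[q,R_V(O)]$. ∎

The **observables** are the $X\in\mathcal F[[e]]$ of ghost number zero with $sX\in\mathcal I[[e]]$. They form a $*$-algebra which is invariant under $\alpha^V_t$ and contains the interacting field strength and current.

## 3 Expansion of the equilibrium state in terms of graphs

We proceed in two steps. First we sum the short range lines in a fixed static background. Then we average over the background. Statements about power series in $e$ are meant order by order.

### 3.1 Thermal propagators

Fix a radial $\varphi\in C_0^\infty(\mathbb R^3)$ with $0\le\varphi\le1$, equal to one near the origin and supported in the unit ball. Define
$$D(\mathbf x)=\int\frac{d^3\mathbf k}{(2\pi)^3}\exp(i\mathbf k\cdot\mathbf x)\frac{\varphi(\mathbf k)}{\beta\mathbf k^2},\qquad C=\mathsf PD,\qquad w^f=w^\beta-C .$$
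The **static covariance** $C$ is smooth and independent of time. From now on we use the representation with contraction $w^f$.

A **background** is a time independent configuration $a$ of the gauge multiplet. We call its component $a_0$ electric and its components $a_i$ magnetic. Put $\omega^f_a(X)=X(a)$, with the Dirac field set to zero. The Gaussian average of $\omega^f_a(X)$ with covariance $C$ is $\omega^\beta(X)$.

The next estimate adapts the arguments of [FL14] and [BDP20] to $w^f$. A superscript $\mathrm c$ denotes connected functions.

**Proposition 3.1.** *Let $B_0,\dots,B_n$ range over bounded subsets of $\mathcal F$, and $a$ over a bounded subset of $C_b^\infty(\mathbb R^3)$. The function*
$$\omega_a^{f,\mathrm c}\big(\alpha_{z_0,\mathbf x_0}B_0\otimes\dots\otimes\alpha_{z_n,\mathbf x_n}B_n\big)$$
*extends continuously from real times to $\operatorname{Im}z_0\le\dots\le\operatorname{Im}z_n\le\operatorname{Im}z_0+\beta$, and is analytic in the interior. Up to the ghost sign, it is unchanged if the last factor is moved to the first place and $z_n$ is replaced by $z_n-i\beta$. For every $L$ there is $L'$ such that it is bounded by a constant times*
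$$\big(1+\max|z_i-z_j|\big)^{L'}\big(1+\max|\mathbf x_i-\mathbf x_j|\big)^{-L}.$$

*Proof.* Shifting the arguments of the functionals by $a$ commutes with time translations. It preserves bounded sets, uniformly over the spatial translates of $a$. So we may take $a=0$.

The function is a finite sum over connected graphs. A line from $i$ to $j>i$ carries $w^f$ translated by $(z_i-z_j,\mathbf x_i-\mathbf x_j)$. The spatial Fourier transform of a line is a sum of terms of three types:

* (a) $\varrho(\mathbf k)\exp(-i\epsilon t)$;
* (b) $\varrho(\mathbf k)\exp(-\beta\epsilon+i\epsilon t)$;
* (c) $\mathsf P$ applied to $\displaystyle\varphi(\mathbf k)\Big[\frac{\cosh(|\mathbf k|(\beta/2-it))}{2|\mathbf k|\sinh(\beta|\mathbf k|/2)}-\frac1{\beta\mathbf k^2}\Big]$.

In (a) and (b), $\varrho$ is smooth with polynomially bounded derivatives. Either $\epsilon=(\mathbf k^2+m^2)^{1/2}$, or $\epsilon=|\mathbf k|$ and $\varrho$ contains the factor $1-\varphi$.

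The bracket in (c) is smooth in $\mathbf k$. Indeed, its first term is an even meromorphic function of $|\mathbf k|$, and the second term is its polar part at zero. Moreover (c) is entire in $t$, and its derivatives grow polynomially in $t$ on horizontal strips.

We multiply (c) by an even cut-off in the relative time of its two legs, equal to one on the supports of the $B_i$, and Fourier transform in that variable too. The line becomes a Schwartz function of its four-momentum, with seminorms polynomial in $|z_i-z_j|$.

The amplitude is now an integral over the line momenta $P=(p_l)$. The integrand consists of the line factors, of the phases $\exp(i\mathbf k_l\cdot(\mathbf x_i-\mathbf x_j))$, and of the product $\hat\Psi(P)$ of the Fourier transformed kernels.

The cyclic move exchanges (a) and (b) on the lines meeting the last vertex, and it preserves (c). It leaves the integrand unchanged up to the ghost sign. One of the $n+1$ cyclic gaps between the imaginary times is at least $\beta/(n+1)$, so we may assume that this is the last gap. Then the exponentials in (a) have modulus at most one, and those in (b) are bounded by $\exp(-\beta\epsilon/(n+1))$.

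The function $\hat\Psi$ and its derivatives are polynomially bounded. They decrease rapidly in a conic neighbourhood of the set where all $p_l\in\overline{V^+}$. Indeed, at the first vertex which meets a nonzero momentum, all nonzero momenta are outgoing, and microcausality applies. Outside this neighbourhood, the momenta of types (b) and (c) make up a fixed fraction of $|P|$.

Hence, apart from the phases, the integrand is a Schwartz function with seminorms polynomial in the $|z_i-z_j|$. This proves continuity, analyticity and cyclicity. Integration by parts in the momenta of a spanning tree gives the spatial decay. ∎

### 3.2 Graphical expansion in a static background

By Proposition 3.1, $\omega^f_a$ has the analyticity and cyclicity properties of a KMS functional. These are the only properties used in the algebraic part of the construction of [Ar73, FL14], which we recall. Put
$$\Omega_a(X)=\omega_a^f\big(X\star U(i\beta)\big),\qquad Z_h(a)=\Omega_a(1),\qquad\omega_{h,a}=\Omega_a/Z_h(a).$$
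The functional $\omega_{h,a}$ is Hermitian and $\alpha^V_t$-invariant. The function $\Omega_a(X\star\alpha^V_zY)$ is continued to $0\le\operatorname{Im}z\le\beta$ by
$$\omega^f_a\Big(X\star U(z)\star\alpha_z\big(Y\star U(i\beta-z)\big)\Big),$$
and its value at $t+i\beta$ is $(-1)^{|X||Y|}\Omega_a(\alpha^V_tY\star X)$.

As in [BDP20], we integrate the imaginary times over a box. The connected function of $\omega_{h,a}$ with arguments $\alpha^V_{iv_1}X_1,\dots,\alpha^V_{iv_p}X_p$ is
$$\sum_{n\geq0}\frac{(-1)^n}{n!}\int_{[0,\beta]^n}du\;\omega^{f,\mathrm c}_a\Big(\mathcal T\,\bigotimes_{i=1}^p\alpha_{iv_i}X_i\otimes\bigotimes_{l=1}^n\alpha_{iu_l}K\Big),\tag{3.1}$$
where $\mathcal T$ orders the factors by increasing imaginary time. For $p=0$ the series gives $\log Z_h(a)$.

**Proposition 3.2.** *The following hold as $h\to1$.*

1. *$\omega_a(X)=\lim\omega_{h,a}(X)$ exists and is covariant under Euclidean motions. At each order it is a polynomial in $a$ whose kernels have smooth Fourier transforms.*
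2. *For Schwartz $a$, $W(a)=\lim\log(Z_h(a)/Z_h(0))$ exists. It is Euclidean invariant and depends only on $a_\mu$. Its $n$-th kernel is $(2\pi)^3\delta(\sum\mathbf k_l)W_n(\mathbf k_1,\dots,\mathbf k_n)$, with $W_n$ smooth and of order at least $n$ in $e$.*
3. *The kernels of $\omega_a(X\star\alpha^V_zY)$ are analytic in the strip and continuous on its closure, with the KMS boundary values. They are polynomially bounded in $z$, locally uniformly in the momenta.*
4. *The kernels of $\omega_a(X\star\alpha_{\mathbf x}Y)-\omega_a(X)\omega_a(\alpha_{\mathbf x}Y)$ tend to zero as $|\mathbf x|\to\infty$, locally uniformly in the momenta.*

*Proof.* Insert $K=\sum_yK_y$ in (3.1). At a given order only finitely many $n$ occur. For $p\ge1$, Proposition 3.1 makes the sum over cells absolutely convergent, uniformly in $h$ and $u$. Each term is eventually independent of $h$. So the limit exists and is the same for all families $h$, which gives covariance.

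The Fourier kernels are the multilinear coefficients obtained when $a$ is a sum of plane waves. Derivatives in their momenta produce only polynomials in the positions of the cells, and these are absorbed by the decay. This proves 1, and the case $p=2$ proves 4.

For 2, note that every term of $\log(Z_h(a)/Z_h(0))$ has a leg evaluated on $a$. The decay of $a$ then makes the sum over all cells converge. For smoothness, take one argument to be a test function and the others plane waves. The functional $K$ contains no $b$ and no ghosts, and each of its factors $A$ comes with a factor $e$.

For 3, write $\alpha^V_{t+iv}Y=\alpha^V_{iv}(\alpha^V_tY)$ and expand $\alpha^V_tY$ in its Dyson series of nested commutators. By causality only cells within distance $O(1+|t|)$ of the origin occur. So each order consists of polynomially many products of real translates of elements of a bounded set, integrated over times between $0$ and $t$. Treat the factors of these products as further external vertices in (3.1). Proposition 3.1 then gives a polynomial bound which is uniform in $h$, and locally uniform convergence on the closed strip. ∎

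Since $s_0$ maps static configurations to static ones, it acts on polynomials in $a$.

**Proposition 3.3.** *In the limit $h\to1$ we have $s_0W=0$ and $s_0\big(\omega_a(X)\big)=\omega_a(sX)$.*

*Proof.* The equation for $U$ gives $\frac d{dt}(s_0U\star U^{-1})=i\alpha^V_t(s_0K)$. By (2.3),
$$s_0U(t)=iU(t)\star\alpha_t(q)-iq\star U(t)+i\int_0^tdt'\,\alpha^V_{t'}(\Xi)\star U(t).$$
Multiply by $X$ on the left, apply $\omega^f_a$ and continue to $t=i\beta$. Cyclicity moves $\alpha_{i\beta}(q)$ to the first place. Since $\omega^f_a$ is an evaluation, it commutes with $s_0$. We obtain
$$s_0\big(\Omega_a(X)\big)=\Omega_a(sX)-(-1)^{|X|}\int_0^\beta du\;\Omega_a\big(X\star\alpha^V_{iu}\Xi\big).\tag{3.2}$$

It suffices to consider compactly supported $a$. In $\Omega_a(\alpha^V_{iu}\Xi)$ the ghost of $\Xi$ has no antighost to contract with, so it is evaluated on $a$. This gives zero once $\operatorname{supp}dh$ is far from $\operatorname{supp}a$. Taking $X=1$ in (3.2), we get $s_0Z_h=0$ for such $h$.

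Now divide (3.2) by $Z_h$. Since $\omega_{h,a}(\alpha^V_{iu}\Xi)=0$, the last term is a connected function of $X$ and $\Xi$. The cells of $\Xi$ recede to infinity, so this term tends to zero by (3.1) and Proposition 3.1. ∎

Define the Debye mass $M>0$ by
$$M^2=4e^2\beta\int\frac{d^3\mathbf p}{(2\pi)^3}\,n_F(1-n_F),\qquad n_F=\frac1{1+\exp\big(\beta\sqrt{\mathbf p^2+m^2}\big)} .$$

**Proposition 3.4.** *$W$ is even in $a$ and in $e$. For $|\mathbf k_l|\le1$, the term of order $o$ in $W_n$ satisfies*
$$|W_n^{[o]}|\lesssim e^o\prod_{l\ \mathrm{magnetic}}|\mathbf k_l| .\tag{3.3}$$
*The kernel $W_2$ does not mix electric and magnetic legs. Its electric entry of order two is $\beta M^2+O(e^2\mathbf k^2)$.*

*Proof.* Charge conjugation reverses the signs of $\phi$ and $j$ and preserves $V$. So does the map $(e,\phi)\mapsto(-e,-\phi)$, except that it fixes $j$. This gives both evenness statements.

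The identity $s_0W=0$ says that $W_n$ vanishes when a magnetic leg is contracted with its momentum. Eliminate the momentum of some other leg by momentum conservation, and differentiate this identity at $\mathbf k_l=0$. We find that $W_n$ vanishes whenever a magnetic momentum $\mathbf k_l$ vanishes.

If there is an electric leg, eliminate its momentum. Taylor's formula, applied once in each magnetic momentum, gives (3.3).

If all legs are magnetic, eliminate a largest momentum, say $\mathbf k_n$. Taylor's formula gives $\prod_{l<n}|\mathbf k_l|$ times derivatives of $W_n$ of order $n-1$, evaluated at points of size $O(|\mathbf k_n|)$. Since $n$ is even, spatial inversion makes $W_n$ an even function. These derivatives are therefore odd, hence $O(|\mathbf k_n|)$. This proves (3.3).

By rotation invariance the mixed entry of $W_2$ is parallel to $\mathbf k$, so it vanishes by transversality. The electric entry is smooth and even, and it remains to compute it at $\mathbf k=0$ to second order. In (3.1) there are two contributions.

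The first is $-\beta\omega^f_a(K^{[2]})$, where $K^{[2]}=-i(T(V,\dot V)-V\star\dot V)$. At zero momentum we may put $a_0=1$ in $V$. In the past of $\dot V$ this turns $V$ into $e\,j^\mu(\partial_\mu\Lambda)$ with $\Lambda=\int_{-\infty}^t\chi$. The contribution vanishes by (2.2).

The second contains two factors $K^{[1]}=\dot V$. For the free Dirac field, the spatial integral of the connected two-point function of $j^0$ is independent of the times. It equals the variance of the charge per unit volume, $4\int n_F(1-n_F)\,d^3\mathbf p/(2\pi)^3$. As $\int\dot\chi=1$, the contribution to $W$ is $\frac12\beta M^2\int a_0^2$. ∎

### 3.3 Computational rules and infrared finiteness

Let $C_\mu$ be $C$ with $\mathbf k^2$ replaced by $\mathbf k^2+\mu^2$ in the denominator, keeping $w^f$ fixed. Consider
$$\frac{\langle Z_h(a)\,\omega_{h,a}(X)\rangle_{C_\mu}}{\langle Z_h(a)\rangle_{C_\mu}},\tag{3.4}$$
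where the brackets are Gaussian averages. For $\mu=0$ this is the Fredenhagen–Lindner functional built on $\omega^\beta$, with volume cut-off $h$.

For $\mu>0$ the covariance is a Schwartz function, and Proposition 3.2 allows the limit $h\to1$. The limit is the sum of the connected graphs with one root $\omega_a(X)$, vertices $W$ and lines $C_\mu$.

We move the Debye term from the vertices to the lines. Put
$$W'=W-\tfrac12\beta M^2\int a_0^2\,d^3\mathbf x,$$
and let $C_{M,\mu}$ be $C_\mu$ with its electric entry replaced by
$$-\frac{\varphi(\mathbf k)}{\beta\big(\mathbf k^2+\mu^2+M^2\varphi(\mathbf k)\big)} .$$
This is the geometric series of the insertions $\beta M^2$. Thus, for $\mu>0$, expanding the new graphs in $M^2$ gives back the limit of (3.4). We write $C_M=C_{M,0}$.

For a polynomial $\Phi(a)$, let $\langle\Phi\rangle$ be the series defined by the following rules.

1. Draw one root, carrying a kernel of $\Phi$. Draw any number of vertices $v$, each carrying a kernel of $W'$ at some order $o_v$.
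2. Pair all legs with lines $C_M$, and keep only connected graphs.
3. Impose momentum conservation at each vertex and integrate over the remaining momenta.
4. Multiply by the symmetry factor and by the ghost sign given by Wick's rule.

**Theorem 3.1.** *Suppose the Fourier kernels of $\Phi$ are bounded by $\|\Phi\|$ for $|\mathbf k_l|\le1$. For $0<e<1$, every graph is absolutely convergent and is the limit as $\mu\to0$ of the same graph with lines $C_{M,\mu}$. Its modulus is bounded by*
$$\mathrm{const}\cdot\|\Phi\|\prod_v e^{o_v/2},\tag{3.5}$$
*with a constant independent of $e$.*

*Proof.* All lines are supported in $|\mathbf k|\le1$. Uniformly in $\mu$, electric lines are $O((\mathbf k^2+M^2)^{-1})$ and all other lines are $O(|\mathbf k|^{-2})$. Recall that $M$ is a positive constant times $e$.

We first remove the bivalent vertices. By Proposition 3.4, such a vertex together with one adjacent line is bounded

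* by $e^{o}$, if it is magnetic;
* by $e^2\mathbf k^2/(\mathbf k^2+M^2)\le e^2$, if it is electric and $o=2$;
* by $e^oM^{-2}$, if it is electric and $o\ge4$.

In every case this is $O(e^{o/2})$. A chain is therefore bounded like a single line of its type, times the factors required by (3.5). The remaining vertices have even valence at least four, and so $o_v\ge4$.

Absorb the factors $|\mathbf k_l|$ of (3.3) into the lines. Then:

* a line between two vertices has supremum $O(M^{-2})$ and $L^1$ norm $O(1)$;
* a line between a vertex and the root is $O(|\mathbf k|^{-1})$ or $O((\mathbf k^2+M^2)^{-1})$, so it has $L^1$ norm $O(1)$ and $L^2$ norm $O(M^{-1/2})$;
* a line from the root to itself has $L^1$ norm $O(1)$.

Bound the root by $\|\Phi\|$ and delete it. The integral factorises over the resulting components. Consider a component with $p\geq1$ vertices. All valences are even, so it is joined to the root by an even number of lines, hence by at least two. Their momenta sum to zero.

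Choose a spanning tree of the component. Bound its $p-1$ lines by their suprema, and integrate the other internal lines in $L^1$. Apply the Cauchy–Schwarz inequality to two of the lines going to the root, and integrate the rest in $L^1$. The component is bounded by a constant times
$$e^{\sum o_v}\,M^{-2(p-1)}M^{-1}.\tag{3.6}$$
Since $o_v-2\ge o_v/2$, this proves (3.5). The majorant does not depend on $\mu$, so dominated convergence gives the limit. ∎

Let $\mathcal R$ be the ring of bounded functions of $e\in(0,1)$, modulo functions which are $O(e^n)$ for every $n$. By Borel's cut-off argument, a series whose terms are $O(e^{\nu_n})$ with $\nu_n\to\infty$ has a unique sum in $\mathcal R$. This sum does not depend on the order of the terms. In particular $\mathbb C[[e]]\subset\mathcal R$.

For $X\in\mathcal F[[e]]$ we define
$$\omega(X)=\big\langle\omega_a(X)\big\rangle\in\mathcal R .\tag{3.7}$$
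A graph whose root has order $o_0$ is $O(e^\nu)$, where $\nu=o_0+\frac12\sum_v o_v$. The orders bound the numbers of legs, so only finitely many graphs have $\nu$ below a given bound. Thus (3.7) is well defined.

### 3.4 The equilibrium state

To prove positivity we need one fact about the free theory.

**Proposition 3.5.** *Let $X\in\mathcal F$ have ghost number zero and $s_0X\in\mathcal I$. Then either $\omega^\beta(X^*\star X)>0$ or $X\in s_0\mathcal F+\mathcal I$.*

*Proof.* We use the representation $w^\beta$ and restrict to solutions, so that $b=\partial\cdot A$. Then $s_0$ is induced by the linear map
$$\mathsf s(c,A,\bar c)=(0,\partial c,\partial\cdot A).$$

Fix $\rho\in C_0^\infty(\mathbb R^4)$ with integral one. On $p$-forms consider the regularized Poincaré operator
$$Qu(x)=\int dy\,\rho(y)\int_0^1d\tau\,\tau^{p-1}\,\iota_{x-y}\,u\big(y+\tau(x-y)\big).$$
It satisfies $dQ+Qd=1$ for $p\ge1$, and $Qdu=u-\int\rho u$ on functions. It is a pseudodifferential operator whose transpose preserves compact supports [CM10], so it is tame.

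If $\Box A=0$ and $\partial\cdot A=0$, differentiation under the integral gives $\Box QA=0$.

Next identify functions with four-forms and vector fields with three-forms, so that the divergence is $d$. Put
$$\sigma u=Qu-d\,G\,Q\,\Box Qu .$$
Then $d\sigma u=u$. If $\Box u=0$, the form $\Box Qu$ is closed, and hence $\Box\sigma u=0$. Thus $\sigma$ is a right inverse of the divergence which maps solutions to solutions.

Set $A'=A-\sigma\,\partial\cdot A$ and $\mathsf k(c,A,\bar c)=(QA',\sigma\bar c,0)$. On solutions, $\Pi=1-\mathsf s\mathsf k-\mathsf k\mathsf s$ is given by
$$\Pi(c,A,\bar c)=\Big(\int\rho c,\;A'-\partial QA',\;0\Big).$$
On the Dirac field let $\mathsf k=0$ and $\Pi=1$.

The operator $1-\Pi^{\otimes n}$ is the graded commutator of $\mathsf s$ with $\sum_i\Pi^{\otimes(i-1)}\otimes\mathsf k\otimes1^{\otimes(n-i)}$. All these maps are composed of tame operators. Since $X$ is closed,
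$$X=X'+s_0Y\mod\mathcal I,\qquad X'=X\circ\Pi,\qquad Y\in\mathcal F .$$
Both $X$ and $X'$ are closed, and $\omega^\beta$ vanishes on $s_0\mathcal F+\mathcal I$. Hence $\omega^\beta(X^*\star X)=\omega^\beta(X'^*\star X')$.

The functional $X'$ does not depend on $\bar c$. Having ghost number zero, it does not depend on $c$ either. It is invariant under $A\mapsto A+\partial\lambda$ with $\Box\lambda=0$. So, on the light cone, its Fourier transformed kernels are transverse in every photon index.

In $\omega^\beta(X'^*\star X')$ each contraction with $\eta_{\mu\nu}$ therefore reduces to a sum over the two physical polarizations. The result is a sum of integrals of squared moduli. The Bose and Fermi weights are strictly positive on both halves of the light cone and of the mass shell.

If this sum is zero, the kernels of $X'$ vanish on all Dirac plane waves and all plane waves in Lorenz gauge. Then $X'$ vanishes on all spatially compact solutions with $\partial\cdot A=0$. Every solution with $\partial\cdot A=0$ agrees with one of these on a given compact set. To see this, cut off the Cauchy data $A_0$ and $A_i$, write the electric field as a curl, and cut off its potential.

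Finally $X'(A)=X'(A')$ and $\partial\cdot A'=0$. Hence $X'\in\mathcal I$. ∎

**Theorem 3.2.** *For every $\beta>0$, the $\mathbb C[[e]]$-linear functional (3.7) has the following properties.*

1. *It is normalized and Hermitian, and $\omega(X)=\omega^\beta(X)+O(e)$ for $X\in\mathcal F$.*
2. *It is invariant under $\alpha^V_t$ and under Euclidean motions. Term by term, $\omega(X\star\alpha_{\mathbf x}Y)\to\omega(X)\omega(Y)$ as $|\mathbf x|\to\infty$.*
3. *It satisfies the KMS condition. For $X,Y$ of ghost number zero, every term of $\omega(X\star\alpha^V_tY)$ extends analytically to $0<\operatorname{Im}z<\beta$ and continuously to the closure. The extension is bounded by $e^\nu$ times a polynomial in $|z|$. Its value at $t+i\beta$ is the corresponding term of $\omega(\alpha^V_tY\star X)$.*
4. *It satisfies the field equations and is BRST invariant: it vanishes on $\mathcal I[[e]]$ and on the range of $s$.*
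5. *It is positive. For every observable $X$, either $\omega(X^*\star X)=0$, or $\omega(X^*\star X)=\kappa e^{2n}(1+O(e))$ with $\kappa>0$ and $n\ge0$.*

*Proof.* **1.** Normalization is immediate. Hermiticity follows from that of $\omega_a$ and from the reality of $W'$ and $C_M$.

By Theorem 3.1, only graphs with no vertices and with root $X(a)$ can fail to be $O(e)$. They give the Gaussian average of $X(a)$ with covariance $C_M$. The Fourier transform of $C_M-C$ has $L^1$ norm $O(M)$, so this average is $\omega^\beta(X)+O(e)$.

**2.** Invariance follows from Proposition 3.2 and from the invariance of $W'$ and $C_M$.

For clustering, Proposition 3.2(4) and Theorem 3.1 allow us to replace the root by $\omega_a(X)\,\omega_a(\alpha_{\mathbf x}Y)$. The graphs in which the two factors are not connected to each other sum to $\omega(X)\omega(Y)$. In any other graph, the total momentum entering the second factor is a nonzero linear function of the integration variables. The integrand is integrable, so the graph tends to zero by the Riemann–Lebesgue lemma.

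**3.** Each graph is a bounded linear functional of the kernel of its root, by (3.5). Apply it to the kernels of Proposition 3.2(3).

**4.** Consider $X=\mathcal E\phi(f)\star Y$. Since $\mathcal Ew^\beta=0$, we have $\mathcal Ew^f=-\mathcal EC$. The Fourier transform of $\mathcal EC$ is a polynomial times $\varphi$. Hence $(\mathcal EC)(f,\cdot)$ is a static Schwartz configuration. Let $\partial_f$ be the derivative with respect to $a$ in this direction.

In the graphs for $\omega_a(X)$, the leg $\mathcal E\phi(f)$ is either evaluated on $a$ or joined to another leg by the static line $-\mathcal EC$. Therefore
$$\omega_a(X)=\big(\mathcal Ea(f)-\partial_fW-\partial_f\big)\,\omega_a(Y)=\big(\ell-\partial_fW'-\partial_f\big)\,\omega_a(Y),$$
where $\ell(a)=\mathcal Ea(f)-\partial_f(W-W')$ is linear in $a$.

We claim that $\ell\,C_M=(\mathcal EC)(f,\cdot)$. Only the electric entry needs to be checked. There $\ell$ has symbol $-(\mathbf k^2+M^2\varphi)$, and both sides have symbol $\varphi/\beta$.

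In a graph with root $\ell\,\Phi$, the line leaving $\ell$ ends either on $\Phi$ or on a vertex. In the second case we merge that vertex into the root. This correspondence between convergent graphs gives
$$\langle\ell\,\Phi\rangle=\langle\partial_f\Phi+\Phi\,\partial_fW'\rangle\quad\text{in }\mathcal R .$$
Taking $\Phi=\omega_a(Y)$, we obtain $\omega(X)=0$. The argument follows a single leg and does not use that the kernel of $X$ is a tensor product. So it applies to every term (2.1), and $\omega$ vanishes on $\mathcal I[[e]]$.

By Proposition 3.3, $\omega(sX)=\langle s_0\,\omega_a(X)\rangle$. On backgrounds $s_0a_0=0$, so the Debye term spoils the $s_0$-invariance of neither $W'$ nor $C_{M,\mu}$. For $\mu>0$, the connected Gaussian expectation of $s_0\Phi$ with any homogeneous orders of $W'$ therefore vanishes. Theorem 3.1 allows the limit $\mu\to0$, and $\omega(sX)=0$.

**5.** We use the deformation argument of [DF99]. The term $X_0$ of order zero in $X$ satisfies the hypothesis of Proposition 3.5. If $\omega^\beta(X_0^*\star X_0)>0$, the claim follows from 1.

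Otherwise $X=sY+I+eX'$, with $Y\in\mathcal F$ of ghost number $-1$ and $I\in\mathcal I$. Since $s^2=0$ and $s$ preserves $\mathcal I[[e]]$, $X'$ is again an observable. Every term of $X^*\star X$ which contains $sY$ or $I$ lies in the sum of $\mathcal I[[e]]$ and the range of $s$. By 4,
$$\omega(X^*\star X)=e^2\,\omega(X'^*\star X').$$
We iterate. If the procedure stops after $n$ steps, we get the second alternative. If it never stops, $\omega(X^*\star X)$ is $O(e^{2n})$ for all $n$, and so it vanishes in $\mathcal R$. ∎

## 4 A practical computation: fluctuations of the electric field

Let $f$ be a real test function supported at positive times, and put
$$E_i=R_V(F_{0i}(f)),\qquad X=\sum_iE_i\star E_i .$$
We show that, for a constant $\gamma$,
$$\omega(X)=\omega^\beta(X^{[0]})+\gamma e^2-\frac{M^3}{4\pi\beta}\Big(\int f\Big)^2+O\big(e^4|\log e|\big).\tag{4.1}$$

By the two symmetries used in Proposition 3.4, the root is even in $e$ and in $a$. At order zero it is a constant plus $\sum_i(\partial_ia_0(f))^2$.

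At order two there are only two gauge fields available from the interaction. So the connected part $\omega_a^{\mathrm c}(E_i\otimes E_i)$ does not depend on $a$, and the correction to $\omega_a(E_i)$ is linear in $a$. The root of order two is thus a constant plus a quadratic form, one of whose legs is $\partial_ia_0(f)$.

The root of order zero, closed by one line, gives
$$-\frac1\beta\int\frac{d^3\mathbf k}{(2\pi)^3}\,|\hat f(0,\mathbf k)|^2\Big(\varphi-\frac{M^2\varphi^2}{\mathbf k^2}+\frac{M^4\varphi^3}{\mathbf k^2(\mathbf k^2+M^2\varphi)}\Big).$$
The first two terms contribute to $\omega^\beta(X^{[0]})$ and to $\gamma$. The third gives the cubic term of (4.1) up to $O(e^4)$, because
$$\int\frac{d^3\mathbf k}{(2\pi)^3}\frac{M^4}{\mathbf k^2(\mathbf k^2+M^2)}=\frac{M^3}{4\pi}.$$

Two more graphs contribute to $\gamma$.

* The root of order two closed by one line. Replacing $C_M$ by $C$ changes it by at most a constant times
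$$e^2\int_{|\mathbf k|\le1}\frac{M^2\,d^3\mathbf k}{|\mathbf k|(\mathbf k^2+M^2)}=O(e^4|\log e|).$$
* The root of order zero with one bivalent vertex of order two. The same replacement changes it by $O(e^4)$.

All other graphs are $O(e^4)$. With the root of order zero, both lines leaving the root gain a factor $|\mathbf k|$. This removes the last factor $M^{-1}$ in (3.6), and it makes the graph with a single bivalent vertex of order four $O(e^4)$. For the remaining graphs, the bounds in the proof of Theorem 3.1 suffice.

The cubic term in (4.1) is the Debye–Hückel correction, which corresponds to the energy density $-M^3/(8\pi\beta)$. For this observable the regularized series (3.4) contains only even powers of $e$. Hence, when $\int f\ne0$, no limit of (3.4) taken order by order in $e$ can reproduce (4.1), and the resummation of Section 3.3 is needed to reach this state.
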